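# Two solves suffice for instance optimality of adaptive finite element methods in two dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Adaptive finite element methods with proven optimality solve the discrete problem on an unbounded number of meshes. The smoothed method analyzed by Bringmann, Lietz, and Praetorius reduces this number by a fixed factor. We prove that two solves are enough in two dimensions, for every tolerance and every polynomial degree. The first solve takes place on a mesh that resolves only the right-hand side. Its residual indicators are averaged with an explicit kernel and then determine the final mesh without further feedback. This mesh is instance optimal: up to constant factors, it meets the tolerance with the least possible number of elements. The result covers coercive, possibly non-symmetric, second-order problems on polygons with piecewise polynomial coefficients and arbitrary square-integrable loads. The key step shows that the indicators on a single mesh give a lower bound for the error on all other shape-regular meshes.

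## 1. Introduction

*Motivation and overview.* An adaptive finite element method (AFEM) repeats the modules SOLVE, ESTIMATE, MARK, and REFINE, although only the last discrete solution is wanted. The smoothed AFEM (S-AFEM) of [MGH21] therefore solves accurately on the first and the last mesh only, and uses a few smoothing iterations in between. The analysis in [BLP26] establishes optimal complexity for a variant that solves on every $L$-th mesh. Its bounds grow exponentially in $L$. Hence $L$ has to stay fixed, and the number of solves still tends to infinity as the tolerance tends to zero.

The question behind [MGH21] thus remains open: is a bounded number of solves compatible with optimality? We show that it is in two dimensions, and that the number can be two.

*State of the art.* Optimal convergence rates go back to [BDD04, Ste07, CKNS08]; see [CFPP14] for an axiomatic account and [GHPS21, BLP26] for inexact solvers. They were recently obtained for every Dörfler parameter below one [DS26] and for maximum marking [Li26]. *Instance optimality* is stronger, since it compares the computed mesh with the best mesh for each individual tolerance. It was proved for a modified maximum strategy and two-dimensional diffusion and Stokes problems in [DKS16, KS16, IP21]. All these methods need an unbounded number of solves.

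Engineering codes often predict the final mesh size directly from the indicators [ZZ87, EJ88]. Such formulas presume that the error already has its asymptotic form, which fails at singularities and in the presence of pollution. Optimal meshes are understood when the solution, or its singular structure, is given [BKP79, GM09, CSX07, Mir12], and lower error bounds of this a priori type appear in [LXX14, Mir12]. We know of no earlier optimality theorem for a mesh predicted from one discrete solution.

*Main results and contributions.* Let $N(\varepsilon)$ be the least number of elements of a bisection mesh on which the residual estimator is at most $\varepsilon$. Algorithm 4 performs two solves and returns a mesh $\mathcal T_\varepsilon$ and an approximation $v_\varepsilon$ with
$$
\eta_\varepsilon(v_\varepsilon)\lesssim\varepsilon\qquad\text{and}\qquad \#\mathcal T_\varepsilon\lesssim N(\varepsilon)\qquad\text{for all }\varepsilon>0 .
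$$
The constants are independent of $\varepsilon$ and of the right-hand side. In particular, every possible algebraic rate is attained.

For polynomial degree $p$, the relevant quantity is the $\ell^\tau$ quasi-norm of the indicators with $\tau=2/(p+1)$. This exponent is familiar from [CSX07, Mir12]. We prove that this quasi-norm bounds the number of elements needed both from above (Theorem 6) and from below (Theorem 9). An $\ell^q$ estimate for indicators with some $q\in(1,2)$ is also central to [DS26]. Here we need $\tau\le1$, and the argument is different.

Our algorithm has the architecture of [MGH21], but it smooths the indicators and not the iterates. We do not prove optimality of the original S-AFEM. Three dimensions and non-polynomial coefficients are not covered, and the two parameters of the algorithm must satisfy problem-dependent thresholds.

*Outline.* Section 2 fixes the setting. Section 3 splits the error into local contributions and bounds their derivatives. Section 4 states the algorithm. Section 5 proves that it meets the tolerance, and Section 6 proves instance optimality. Appendix A contains the regularity estimates.

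## 2. Preliminaries

### 2.1. Model problem

Let $\Omega\subset\mathbb R^2$ be a bounded polygonal Lipschitz domain with a conforming triangulation $\mathcal T_0$, whose vertex set is $V_0$. We consider
$$
\mathcal Lu:=-\operatorname{div}(A\nabla u)+\boldsymbol b\cdot\nabla u+cu=f-\operatorname{div}\boldsymbol f\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega .
$$
Here $f\in L^2(\Omega)$, and $A,\boldsymbol b,c,\boldsymbol f$ are polynomials on each element of $\mathcal T_0$. The matrix $A$ is symmetric and uniformly positive definite. We write $\|\cdot\|_S$ for the $L^2(S)$ norm and omit $S=\Omega$. The form
$$
a(v,w):=(A\nabla v,\nabla w)+(\boldsymbol b\cdot\nabla v+cv,w)
$$
is assumed to be coercive on $H^1_0(\Omega)$. The solution satisfies $a(u,v)=(f,v)+(\boldsymbol f,\nabla v)$ for all $v\in H_0^1(\Omega)$.

Fix $p\ge1$. Fix $m\ge p$ such that, elementwise, $\boldsymbol f$, $\mathcal Lv$, and $A\nabla v$ have degree at most $m$ for all $v\in\mathbb P_p$. Unless stated otherwise, constants hidden in $\lesssim$ depend only on $\Omega,\mathcal T_0,A,\boldsymbol b,c,p,m$ and the exponent $\alpha$ of Section 3.

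### 2.2. Triangulations and refinement

Let $\mathbb T$ be the set of conforming meshes obtained from $\mathcal T_0$ by newest-vertex bisection. Their closed triangles have finitely many shapes up to translation and dilation. We write $\operatorname{refine}(\mathcal T,\mathcal M)$ for the coarsest refinement in which all elements of $\mathcal M$ are bisected. A *uniform refinement* splits each triangle into four by three bisections.

The closure estimate [BDD04, KPP13] states that $\mathcal T_{j+1}=\operatorname{refine}(\mathcal T_j,\mathcal M_j)$ for $j<J$ implies
$$
\#\mathcal T_J-\#\mathcal T_0\lesssim\sum_{j<J}\#\mathcal M_j. \tag{1}
$$
Every $\mathcal T\in\mathbb T$ can be reached with at most $\#\mathcal T$ marked elements in total.

For $K\in\mathcal T\in\mathbb T$, let $h_K:=|K|^{1/2}$, let $x_K$ be the barycenter, and let $\omega_K$ be the union of the elements touching $K$. For $\mathcal S\subseteq\mathcal T$, set $\omega_{\mathcal S}:=\bigcup_{K\in\mathcal S}\omega_K$. Let $\rho_K(x)$ be the distance from $x$ to the three vertices of $K$, and put $\delta_K:=\operatorname{dist}(x_K,V_0)\gtrsim h_K$.

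Touching elements have comparable size. Moreover, there is $c_0>0$ such that
$$
\operatorname{dist}(K,K')\ge c_0\max\{h_K,h_{K'}\},\qquad \operatorname{dist}(z,K)\ge c_0h_K \tag{2}
$$
for disjoint $K,K'\in\mathcal T$ and vertices $z\notin K$. Consequently, for every nonempty set $V$ of vertices of $\mathcal T$ and every $R\in(0,\infty]$,
$$
\min\{R,\operatorname{dist}(x,V)\}\gtrsim\frac{\rho_K(x)}{h_K}\min\{R,\operatorname{dist}(x_K,V)\}\quad\text{if }\operatorname{dist}(x,K)\le\frac{c_0h_K}2. \tag{3}
$$
Indeed, if $V\cap K=\emptyset$, the two distances to $V$ are comparable. Otherwise, $\operatorname{dist}(x,V)\gtrsim\rho_K(x)$ and $\operatorname{dist}(x_K,V)\lesssim h_K$.

### 2.3. Discretization

For $\mathcal T_h\in\mathbb T$, let $\mathcal X_h\subset H^1_0(\Omega)$ be the Lagrange space of degree $p$, and let $u_h\in\mathcal X_h$ be the Galerkin solution. Let $I_h$ be Lagrange interpolation, and let $J_h\colon H^1_0(\Omega)\to\mathcal X_h$ be the Scott–Zhang projection [SZ90]. The nodal values of $J_hv$ are integrals of $v$ against polynomials over an edge or a triangle, and
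$$
h_K^{-1}\|v-J_hv\|_K+h_K^{-1/2}\|v-J_hv\|_{\partial K}+\|\nabla J_hv\|_K\lesssim\|\nabla v\|_{\omega_K}. \tag{4}
$$
We abbreviate the local interpolation and best-approximation errors by
$$
i_K(w):=\|\nabla(w-I_hw)\|_K,\qquad e_S(w):=\min_{P\in\mathbb P_p}\|\nabla(w-P)\|_S .
$$

### 2.4. Error estimator

For $v_h\in\mathcal X_h$, the residual indicators are
$$
\eta_h(K,v_h)^2:=h_K^2\|f-\operatorname{div}\boldsymbol f-\mathcal Lv_h\|_K^2+h_K\big\|[\![(A\nabla v_h-\boldsymbol f)\cdot n]\!]\big\|^2_{\partial K\cap\Omega}.
$$
Let $f_h$ be the elementwise $L^2$ projection of $f$ onto $\mathbb P_m$, and set $\operatorname{osc}(K):=h_K\|f-f_h\|_K$. Let $\zeta_K$ be the indicator of $v_h$ with $f$ replaced by $f_h$. Then
$$
\eta_h(K,v_h)^2=\zeta_K^2+\operatorname{osc}(K)^2 .
$$
We write $\eta_h(v_h)$ and $\operatorname{osc}_h$ for the $\ell^2$ sums over $\mathcal T_h$, and $\zeta(\mathcal S)$ for the $\ell^2$ sum over $\mathcal S$. Standard results [Ver13] give
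$$
\eta_h(u_h)\simeq\|\nabla(u-u_h)\|+\operatorname{osc}_h,\qquad|\eta_h(K,v_h)-\eta_h(K,v_h')|\lesssim\|v_h-v_h'\|_{H^1(\omega_K)}. \tag{5}
$$
Finally, we define
$$
N(\varepsilon):=\min\{\#\mathcal T_h:\mathcal T_h\in\mathbb T,\ \eta_h(u_h)\le\varepsilon\}
$$
and
$$
\tau:=\frac2{p+1},\qquad\eta_{h,\tau}(v_h):=\Big(\sum_{K\in\mathcal T_h}\eta_h(K,v_h)^\tau\Big)^{1/\tau}.
$$
Note that $\tau\le1$ and $1/\tau-1/2=p/2$.

## 3. Local contributions to the error

### 3.1. Weighted regularity

For $0<\alpha<1$, define the scale-invariant seminorm
$$
[w]_K:=\sup_{x\in\operatorname{int}K}h_K^\alpha\,\rho_K(x)^{p+1-\alpha}\,|\nabla^{p+1}w(x)| .
$$
A *polynomial load* on $\mathcal T\in\mathbb T$ is a functional $G(v)=\sum_T(g_T,v)_T+\sum_E(g_E,v)_E$ with densities of degree at most $m$ on the triangles and edges of $\mathcal T$. The following lemma is proved in Appendix A.

**Lemma 1 (pointwise bounds).** *There is $\alpha_0\in(0,1/2)$ such that the following holds for $0<\alpha\le\alpha_0$. Let $w\in H^1_0(\Omega)$ satisfy $a(w,\cdot)=G$.*

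*(i) If $G$ is a polynomial load on $\mathcal T$ and $K\in\mathcal T$, with $|g_T|\le Mh_K^{-2}$ and $|g_E|\le Mh_K^{-1}$ on $\omega_K$, then $[w]_K\lesssim M+\|\nabla w\|$.*

*(ii) Let $S\subset\overline\Omega$ be closed with $\operatorname{diam}S\le H$, and suppose $|G(v)|\le M\|\nabla v\|_S$ for all $v\in H^1_0(\Omega)$. If $x\in\Omega$ lies on no edge of $\mathcal T_0$ and $R:=\operatorname{dist}(x,S)>0$, then*
$$
|\nabla^{p+1}w(x)|\lesssim MH^\alpha R^{-2\alpha}\min\{R,\operatorname{dist}(x,V_0)\}^{\alpha-p-1}.
$$

From now on, $0<\alpha\le\alpha_0$. We put $\beta:=\alpha\tau$ and $\beta_0:=\alpha_0\tau$.

**Lemma 2 (interpolation).** *Let $K\in\mathcal T\in\mathbb T$ and $w\in C^{p+1}(\operatorname{int}K)$. Let $P$ be the Taylor polynomial of degree $p$ at $x_K$, and let $q:=2+\alpha$. If $[w]_K<\infty$, then $w$ is continuous on $K$ and*
$$
|\nabla(w-P)|\lesssim[w]_Kh_K^{-\alpha}\rho_K^{\alpha-1},\qquad i_K(w)\lesssim h_K^{1-2/q}\|\nabla(w-P)\|_{L^q(K)}\lesssim[w]_K. \tag{6}
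$$
*If $|\nabla^{p+1}w|\le M\min\{R,\operatorname{dist}(\cdot,V)\}^{\alpha-p-1}$ in $K$, with $R,V$ as in (3), then*
$$
i_K(w)\lesssim[w]_K\lesssim Mh_K^{p+1}\min\{R,\operatorname{dist}(x_K,V)\}^{\alpha-p-1}. \tag{7}
$$

*Proof.* Let $y$ be the point on the segment from $x\in K$ to $x_K$ at distance $t$ from $x$. Shape regularity gives $\rho_K(y)\ge\operatorname{dist}(y,\partial K)\gtrsim t$. Also $\rho_K(y)\ge\rho_K(x)-t$, so that $\rho_K(y)\gtrsim\rho_K(x)+t$. Taylor's formula yields
$$
|\nabla(w-P)(x)|\lesssim[w]_Kh_K^{-\alpha}\int_0^\infty t^{p-1}(\rho_K(x)+t)^{\alpha-p-1}\,dt\lesssim[w]_Kh_K^{-\alpha}\rho_K(x)^{\alpha-1}.
$$
Since $q(1-\alpha)<2<q$, the embedding $W^{1,q}(K)\subset C(K)$ and scaling prove (6). Inserting (3) into the definition of $[w]_K$ proves (7). ∎

### 3.2. Decomposition of the residual

Fix $\mathcal T_h\in\mathbb T$ and $v_h\in\mathcal X_h$. The residual with projected data is $\mathcal R=\sum_K\mathcal R_K$, where
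$$
\mathcal R_K(v):=(f_h-\operatorname{div}\boldsymbol f-\mathcal Lv_h,v)_K-\tfrac12\big([\![(A\nabla v_h-\boldsymbol f)\cdot n]\!],v\big)_{\partial K\cap\Omega}.
$$
Define $G_K(v):=\mathcal R_K(v-J_hv)$, and let $w_K\in H^1_0(\Omega)$ solve $a(w_K,\cdot)=G_K$. These functions are used only in the analysis.

For $\mathcal S\subseteq\mathcal T_h$, let $G_{\mathcal S}$ and $w_{\mathcal S}$ denote the sums over $K\in\mathcal S$. By (4),
$$
G_{\mathcal S}|_{\mathcal X_h}=0,\qquad|G_{\mathcal S}(v)|\lesssim\zeta(\mathcal S)\|\nabla v\|_{\omega_{\mathcal S}},\qquad\|\nabla w_{\mathcal S}\|\lesssim\zeta(\mathcal S). \tag{8}
$$
By scaling, $G_K$ is a polynomial load supported in $\omega_K$. Its densities are $\lesssim\zeta_Kh_K^{-2}$ on triangles and $\lesssim\zeta_Kh_K^{-1}$ on edges.

For two elements of the same mesh, put $d=d(K,K'):=h_K+h_{K'}+|x_K-x_{K'}|$ and
$$
\kappa(K,K'):=|K|\,h_{K'}^\beta\,d^{-2\beta}\min\{d,\delta_K\}^{\beta-2}. \tag{9}
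$$

**Proposition 3 (a posteriori regularity).** *The function $w:=w_{\mathcal T_h}$ satisfies*
$$
\|\nabla(u-v_h-w)\|\lesssim\operatorname{osc}_h+\|\nabla(u_h-v_h)\|, \tag{10}
$$
$$
[w]_K^\tau\lesssim\sum_{K'\in\mathcal T_h}\kappa(K,K')\,\zeta_{K'}^\tau\quad\text{for all }K\in\mathcal T_h. \tag{11}
$$
*Moreover,*
$$
\sum_{K\in\mathcal T_h}\kappa(K,K')\lesssim1\quad\text{for all }K'\in\mathcal T_h. \tag{12}
$$

*Proof.* **Step 1.** For $v\in H^1_0(\Omega)$, we have
$$
a(u-v_h-w,v)=(f-f_h,v)+\mathcal R(J_hv)=(f-f_h,v-J_hv)+a(u_h-v_h,J_hv).
$$
Coercivity and (4) give (10).

**Step 2.** We claim that $[w_{K'}]_K\lesssim\kappa(K,K')^{1/\tau}\zeta_{K'}$. If $K$ touches $\omega_{K'}$, then $\kappa(K,K')\simeq1$ and Lemma 1(i) applies. Otherwise, (2) shows that $\operatorname{dist}(x,\omega_{K'})\simeq d$ for $x\in K$. Lemma 1(ii) and (7) then give
$$
[w_{K'}]_K\lesssim\zeta_{K'}h_{K'}^\alpha d^{-2\alpha}h_K^{p+1}\min\{d,\delta_K\}^{\alpha-p-1}.
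$$
This is the claim, because $(p+1)\tau=2$. Since $\tau\le1$, summation over $K'$ proves (11).

**Step 3.** For $x\in K$, we have $d(K,K')\simeq d(x):=h_{K'}+|x-x_{K'}|$ and $\operatorname{dist}(x,V_0)\lesssim\delta_K$. Hence
$$
\sum_K\kappa(K,K')\lesssim h_{K'}^\beta\int_\Omega d(x)^{-2\beta}\big(d(x)^{\beta-2}+\operatorname{dist}(x,V_0)^{\beta-2}\big)\,dx .
$$
On the region where $d(x)\simeq2^jh_{K'}$, the bracket has integral $\lesssim(2^jh_{K'})^\beta$. The right-hand side is therefore $\lesssim\sum_{j\ge0}2^{-j\beta}$. ∎

## 4. Adaptive algorithm with two solves

**Algorithm 4.** The input consists of a tolerance $\varepsilon>0$ and parameters $r\in\mathbb N_0$ and $0<\beta<1$.

**(I) DATA.** Starting from $\mathcal T_0$, refine an element with largest $\operatorname{osc}(K)$ until the total oscillation is at most $\sqrt2\,\varepsilon$. Call the result $\mathcal T_H$. Let $\mathcal T_h$ be its $r$-fold uniform refinement.

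**(II) SOLVE & ESTIMATE.** Compute $v_h\in\mathcal X_h$ with $\|\nabla(u_h-v_h)\|\le\varepsilon$, and compute its indicators.

**(III) SMOOTH.** With the kernel (9), compute
$$
W_K:=\sum_{K'\in\mathcal T_h}\kappa(K,K')\,\eta_h(K',v_h)^\tau,\qquad W:=\sum_{K\in\mathcal T_h}W_K,\qquad\vartheta:=(\varepsilon^2/W)^{1/p},
$$
where $\vartheta:=\infty$ if $W=0$. For a triangle $T\subseteq K\in\mathcal T_h$, define the *predicted indicator*
$$
\pi(T):=W_K\,h_K^{-\beta}\,|T|\,\rho_K(x_T)^{\beta-2}.
$$

**(IV) MARK & REFINE.** Starting from $\mathcal T_h$, refine all elements with $\pi(T)>\vartheta$, and repeat until none is left. Call the result $\mathcal T_\varepsilon$.

**(V) SOLVE.** Compute $v_\varepsilon\in\mathcal X_\varepsilon$ with $\|\nabla(u_\varepsilon-v_\varepsilon)\|\le\varepsilon$.

Steps (I), (III), and (IV) involve no linear system for the PDE. Step (I) is greedy tree approximation in the spirit of [BD04]. Inside each element of $\mathcal T_h$, step (IV) creates a graded mesh of the type used in [BKP79, GM09].

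**Remark 5 (evaluation of the weights).** Replacing the $W_K$ by uniformly equivalent numbers changes only the constants below. We have
$$
\kappa(K,K')\simeq|K|h_{K'}^\beta\big(d^{-2-\beta}+\delta_K^{\beta-2}d^{-2\beta}\big),
$$
and $d\simeq|x_K-x_{K'}|$ for $K\ne K'$. A well-separated pair decomposition [CK95] therefore yields such numbers in $O(\#\mathcal T_h\log\#\mathcal T_h)$ operations.

## 5. Error control on the predicted mesh

The first main result holds for every $r$.

**Theorem 6 (error control).** *Let $0<\beta\le\beta_0$. For all $\varepsilon>0$ and $r\in\mathbb N_0$, Algorithm 4 terminates, and*
$$
\|\nabla(u-v_\varepsilon)\|+\eta_\varepsilon(v_\varepsilon)\lesssim\varepsilon, \tag{13}
$$
$$
\#\mathcal T_h\lesssim4^rN(\varepsilon),\qquad\#\mathcal T_\varepsilon\lesssim\#\mathcal T_h+\big(\eta_{h,\tau}(v_h)/\varepsilon\big)^{2/p}. \tag{14}
$$

*Proof.* The proof has three steps.

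**Step 1 (data mesh).** Let $\mathcal T_*$ attain $n:=N(\varepsilon)$. Its squared oscillation is at most $\varepsilon^2$, and its elements have fewer than $n$ strict ancestors. The squared oscillations of two children sum to at most half that of their parent.

In any mesh, the elements contained in elements of $\mathcal T_*$ thus contribute at most $\varepsilon^2$. As long as step (I) continues, some strict ancestor in the current mesh must have $\operatorname{osc}(K)^2>\varepsilon^2/n$. So does the marked element.

Among the descendants of $\mathcal T_*$ of generation $j\ge0$, at most $2^{-j}n$ have this property. Hence at most $3n$ elements are ever marked, and (1) gives $\#\mathcal T_H\lesssim n$.

**Step 2 (size of the predicted mesh).** Assume $W>0$, since step (IV) is void otherwise. Fix $K\in\mathcal T_h$ and put $M:=W_K/\vartheta$. A descendant $T$ of $K$ of generation $j$ has $\pi(T)>\vartheta$ exactly if
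$$
\big(\rho_K(x_T)/h_K\big)^{2-\beta}<M2^{-j}.
$$
Since $h_T\lesssim\rho_K(x_T)$, these triangles lie in three discs of radius $\lesssim h_K(M2^{-j})^{1/(2-\beta)}$. Comparing areas, their total number is
$$
\lesssim\sum_{j\ge0}2^j\min\big\{1,(M2^{-j})^{2/(2-\beta)}\big\}\lesssim M .
$$
Step (IV) therefore marks $\lesssim W/\vartheta=W^{1+1/p}\varepsilon^{-2/p}$ triangles. By (12), $W\lesssim\eta_{h,\tau}(v_h)^\tau$. Since $\tau(1+1/p)=2/p$, the closure estimate proves (14).

**Step 3 (error).** Let $w$ be as in Proposition 3, so that $[w]_K^\tau\lesssim W_K$. By Lemma 2, $w$ is continuous on each element. Since $w\in H_0^1(\Omega)$, it follows that $I_\varepsilon w\in\mathcal X_\varepsilon$.

For $T\in\mathcal T_\varepsilon$ with $T\subseteq K\in\mathcal T_h$, apply (7) on $T$, with $R=\infty$ and $V$ the vertex set of $K$. This gives
$$
i_T(w)^\tau\lesssim[w]_K^\tau h_K^{-\beta}|T|\rho_K(x_T)^{\beta-2}\lesssim\pi(T)\le\vartheta .
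$$
Since $\rho_K\lesssim\rho_K(x_T)$ on $T$,
$$
\sum_{T\in\mathcal T_\varepsilon}\pi(T)\lesssim\sum_{K\in\mathcal T_h}W_Kh_K^{-\beta}\int_K\rho_K^{\beta-2}\,dx\lesssim W .
$$
With $2/\tau=p+1$, we obtain $\|\nabla(w-I_\varepsilon w)\|^2\lesssim\vartheta^pW=\varepsilon^2$. If $W=0$, then $w=0$ and the same bound holds.

Together with (10), this shows $\|\nabla(u-v_h-I_\varepsilon w)\|\lesssim\varepsilon$. Céa's lemma, $\operatorname{osc}_\varepsilon\le\sqrt2\,\varepsilon$, and (5) prove (13). ∎

## 6. Instance optimality

**Theorem 7 (instance optimality with two solves).** *There is $r_0\in\mathbb N$, depending only on $\Omega,\mathcal T_0,A,\boldsymbol b,c,p,m$, with the following property. For $r\ge r_0$ and $0<\beta\le\beta_0$, there is $C_{\rm opt}$, depending in addition only on $r$ and $\beta$, such that Algorithm 4 guarantees*
$$
\|\nabla(u-v_\varepsilon)\|+\eta_\varepsilon(v_\varepsilon)\le C_{\rm opt}\,\varepsilon,\qquad\#\mathcal T_\varepsilon\le C_{\rm opt}\,N(\varepsilon)
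$$
*for all $f\in L^2(\Omega)$ and all $\varepsilon>0$.*

As in [BLP26], let $\|u\|_{\mathbb A_s}$ be the supremum over $N\in\mathbb N_0$ of $(N+1)^s$ times the least Galerkin estimator on meshes with at most $\#\mathcal T_0+N$ elements.

**Corollary 8 (best meshes and rates).** *In the setting of Theorem 7, every $\mathcal T_*\in\mathbb T$ with $C_{\rm opt}\#\mathcal T_*<\#\mathcal T_\varepsilon$ satisfies $\eta_\varepsilon(v_\varepsilon)\le C_{\rm opt}\,\eta_*(u_*)$. Moreover, for every $s>0$ and $\varepsilon\le\|u\|_{\mathbb A_s}$,*
$$
(\#\mathcal T_\varepsilon)^s\,\eta_\varepsilon(v_\varepsilon)\le C_{\rm opt}^{1+s}(\#\mathcal T_0+1)^s\,\|u\|_{\mathbb A_s}.
$$

*Proof.* In the first case, $\#\mathcal T_*<N(\varepsilon)$ and hence $\eta_*(u_*)>\varepsilon$. The second claim follows from $N(\varepsilon)\le\#\mathcal T_0+(\|u\|_{\mathbb A_s}/\varepsilon)^{1/s}$. ∎

In view of (14), it remains to bound $\eta_{h,\tau}(v_h)$. The next theorem does so in terms of an arbitrary competing mesh, which need not come from bisection.

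**Theorem 9 (a posteriori lower bound for all meshes).** *There is $r_0$ as in Theorem 7 such that the following holds. Let $\mathcal T_h$ be the $r$-fold uniform refinement of some $\mathcal T_H\in\mathbb T$ with $r\ge r_0$, and let $v_h\in\mathcal X_h$. Let $\mathcal P$ be any partition of $\Omega$ into triangles whose angles are at least $\gamma>0$. Then*
$$
\eta_{h,\tau}(v_h)\lesssim(\#\mathcal P+\#\mathcal T_h)^{p/2}\Big[\Big(\sum_{T\in\mathcal P}e_T(u)^2\Big)^{1/2}+\operatorname{osc}_h+\|\nabla(u_h-v_h)\|\Big],
$$
*where the hidden constant depends also on $r$ and $\gamma$.*

The proof rests on two lemmas, in both of which we take $\alpha=\alpha_0$. The first says that pollution cannot inflate the indicators in $\ell^\tau$. Separating local error from pollution is the theme of [NS74].

**Lemma 10 ($\ell^\tau$ efficiency).** *There is $r_0$ such that the following holds for $\mathcal T_h$ as in Theorem 9. If $v_h\in\mathcal X_h$ satisfies $\mathcal R|_{\mathcal X_h}=0$ and $w:=w_{\mathcal T_h}$, then*
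$$
\sum_{K\in\mathcal T_h}\zeta_K^\tau\lesssim4^r\sum_{K\in\mathcal T_h}i_K(w)^\tau .
$$

*Proof.* We identify each $Q\in\mathcal T_H$ with the set of its $4^r$ fine elements, which defines $\zeta(Q)$ and $w_Q$. An integer $n\ge1$ will be chosen at the end. All hidden constants in this proof are independent of $n$ and $r$.

**Step 1 (a good neighborhood).** Fix $Q\in\mathcal T_H$, and put $H:=h_Q$ and $t:=c_0H/(4n)$. Let $\mathcal N$ consist of the fine elements in the coarse patch $\omega_Q$, and set $Z_Q:=\zeta(\mathcal N)$. By (2),
$$
\mathcal S_j:=\{K\in\mathcal T_h:\operatorname{dist}(K,Q)\le jt\}\subseteq\mathcal N\qquad\text{for }1\le j\le n+1 .
$$
Elements of $\mathcal N$ have size $h\simeq2^{-r}H$. For all sufficiently large $r$, depending on $n$ but not on $Q$, we therefore have:

- (a) $\operatorname{diam}\omega_K\le t/4$ for all $K\in\mathcal N$;
- (b) the first three layers of fine elements around $Q$ belong to $\mathcal S_1$;
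- (c) the fine elements touching any $Q'\in\mathcal T_H$ lie within distance $c_0h_{Q'}/4$ of $Q'$;
- (d) $n^{p+2}2^{-\alpha r}\le n^{-1/2}$.

By the pigeonhole principle, there is $j\le n$ with $\zeta(\mathcal S_{j+1}\setminus\mathcal S_j)^2\le Z_Q^2/n$. Put $\mathcal S:=\mathcal S_j$. By (a), $\omega_{\mathcal S}$ lies within distance $c_0H/2$ of $Q$.

**Step 2 (splitting).** The residual is piecewise polynomial. The bubble function technique [Ver13] thus provides $v\in H_0^1(\Omega)$, supported in the fine elements touching $Q$, with $\|\nabla v\|\lesssim\zeta(Q)$ and $\zeta(Q)^2\lesssim\mathcal R(v)$. By (b), $G_K(v)=0$ for $K\notin\mathcal S$. Therefore
$$
\mathcal R(v)=\mathcal R(v-J_hv)=G_{\mathcal S}(v)=a(w_{\mathcal S},v),
$$
and hence $\zeta(Q)\lesssim\|\nabla w_{\mathcal S}\|$. Coercivity gives $\zeta(Q)^2\lesssim G_{\mathcal S}(w_{\mathcal S})$, and
$$
G_{\mathcal S}(w_{\mathcal S})=G_{\mathcal S}(w)-G_{\mathcal S}(w_{\mathcal S_{j+1}\setminus\mathcal S})-G_{\mathcal S}(w_{\mathcal N\setminus\mathcal S_{j+1}})-\sum_{Q'\cap Q=\emptyset}G_{\mathcal S}(w_{Q'}). \tag{15}
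$$
By (8), the second term is $\lesssim n^{-1/2}Z_Q^2$ in modulus. For the other terms, we use
$$
|G_{\mathcal S}(y)|=|G_{\mathcal S}(y-I_hy)|\lesssim Z_Q\|\nabla(y-I_hy)\|_{\omega_{\mathcal S}}. \tag{16}
$$
In particular, the first term is $\lesssim Z_QX_Q$, where $X_Q^2:=\sum_{K\in\mathcal N}i_K(w)^2$.

**Step 3 (distant sources are well resolved).** Suppose that $|\nabla^{p+1}y|\le M\min\{R,\operatorname{dist}(\cdot,V_0)\}^{\alpha-p-1}$ elementwise on $\omega_{\mathcal S}$. By (3) for $Q$,
$$
|\nabla^{p+1}y|\lesssim M'\rho_Q^{\alpha-p-1},\qquad M':=M\big(\min\{R,\delta_Q\}/H\big)^{\alpha-p-1}.
$$
Now (7) gives $i_K(y)\lesssim M'h^\alpha\big(h/\rho_Q(x_K)\big)^{p+1-\alpha}$ for $K\subseteq\omega_{\mathcal S}$. We have $\rho_Q(x_K)\gtrsim h$, and there are $\lesssim4^k$ such elements with $\rho_Q(x_K)\simeq2^kh$. Since $p+1-\alpha>1$, summing the squares yields
$$
\|\nabla(y-I_hy)\|_{\omega_{\mathcal S}}\lesssim M'h^\alpha\simeq2^{-\alpha r}MH^{p+1}\min\{R,\delta_Q\}^{\alpha-p-1}. \tag{17}
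$$

For $y=w_{\mathcal N\setminus\mathcal S_{j+1}}$, the support of the load has diameter $\lesssim H$. By (a), its distance from $\omega_{\mathcal S}$ is at least $t/2$. Lemma 1(ii) allows us to take $R=t$ and $M\simeq Z_QH^\alpha t^{-2\alpha}$. By (d), the bound (17) is then
$$
\lesssim n^{p+1+\alpha}2^{-\alpha r}Z_Q\le n^{-1/2}Z_Q .
$$

For $y=w_{Q'}$ with $Q'\cap Q=\emptyset$, (2) and (c) show that each point of $\omega_{\mathcal S}$ has distance $\simeq d(Q,Q')$ from the support of the load. Lemma 1(ii) allows us to take $R=d(Q,Q')$ and $M\simeq\zeta(Q')h_{Q'}^\alpha R^{-2\alpha}$. The bound (17) is then
$$
\lesssim2^{-\alpha r}\kappa(Q,Q')^{1/\tau}\zeta(Q').
$$

**Step 4 (absorption).** Put $Y_Q:=\sum_{Q'\in\mathcal T_H}\kappa(Q,Q')^{1/\tau}\zeta(Q')$. From (15), (16), Step 3, and (d),
$$
\zeta(Q)^2\lesssim Z_Q\big(X_Q+n^{-1/2}Z_Q+n^{-1/2}Y_Q\big).
$$
Young's inequality gives
$$
\zeta(Q)\lesssim n^{1/4}X_Q+n^{-1/4}(Z_Q+Y_Q).
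$$
Bounded overlap of the patches and (12) on $\mathcal T_H$ imply $\sum_Q(Z_Q^\tau+Y_Q^\tau)\lesssim\sum_Q\zeta(Q)^\tau$. Hence
$$
\sum_Q\zeta(Q)^\tau\lesssim n^{\tau/4}\sum_Ki_K(w)^\tau+n^{-\tau/4}\sum_Q\zeta(Q)^\tau .
$$
Fix $n$ so large that the last term is absorbed. Then fix $r_0$ such that (a)–(d) hold for $r\ge r_0$. The claim follows from $\sum_K\zeta_K^\tau\le4^r\sum_Q\zeta(Q)^\tau$. ∎

The second lemma says that, where the load is polynomial, no mesh reduces the interpolation error faster than with rate $p/2$, up to a small remainder.

**Lemma 11 (saturation).** *For all $\mu,\gamma>0$ there is $C_\mu$ with the following property. Let $K\in\mathcal T\in\mathbb T$, let $w\in H^1(K)$ satisfy $\mathcal Lw\in\mathbb P_m$ and $[w]_K<\infty$, and let $\mathcal P$ be as in Theorem 9. Then*
$$
i_K(w)^\tau\le\mu\,[w]_K^\tau+C_\mu\sum_{T\in\mathcal P}e_{T\cap K}(w)^\tau .
$$

*Proof.* **Step 1 (compactness).** Suppose that the claim fails. All three terms are invariant under translations, dilations, and addition of polynomials of degree $p$ to $w$. After rescaling and passing to a subsequence, we obtain a fixed triangle $K$, functions $w_n$, and partitions $\mathcal P_n$ with
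$$
i_K(w_n)=1,\qquad[w_n]_K\le\mu^{-1/\tau},\qquad\sum_{T\in\mathcal P_n}e_{T\cap K}(w_n)^\tau\to0 .
$$
We may assume that the Taylor polynomial of degree $p$ of $w_n$ at $x_K$ vanishes. The rescaled operators $\mathcal L_n$ are uniformly elliptic, their coefficients are bounded in every $C^k(K)$, and $\mathcal L_nw_n\in\mathbb P_m$.

By (6), $(w_n)$ is bounded in $H^1(K)$. So $(\mathcal L_nw_n)$ is bounded in $H^{-1}(K)$, and hence in every norm on $\mathbb P_m$. Interior regularity and the Arzelà–Ascoli theorem provide a subsequence that converges in $C^{p+1}_{\rm loc}(\operatorname{int}K)$ to some $w$.

**Step 2 (the limit vanishes).** Suppose that $\nabla^{p+1}w(x_0)\ne0$ at an interior point $x_0$. Let $Y$ be the homogeneous polynomial of degree $p+1$ with this derivative. Then $e_B(Y)=c_Y\sigma^{p+1}$ on every disc $B$ of radius $\sigma$, with $c_Y>0$.

Choose $\sigma_0$ so small that $B_{2\sigma_0}(x_0)$ is compactly contained in $\operatorname{int}K$ and that $\nabla^{p+1}(w_n-Y)$ is sufficiently small there for all large $n$. Taylor's theorem then gives $e_B(w_n)\ge c_Y\sigma^{p+1}/2$ for every disc $B\subseteq B_{2\sigma_0}(x_0)$ of radius $\sigma$.

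Each $T\in\mathcal P_n$ that meets $B_{\sigma_0}(x_0)$ contains such a disc of radius $\gtrsim\min\{h_T,\sigma_0\}$. To see this, shrink $T$ towards a point of the intersection. These triangles cover $B_{\sigma_0}(x_0)$, and $(p+1)\tau=2$. Summing over them, we find
$$
\sum_Te_{T\cap K}(w_n)^\tau\gtrsim c_Y^\tau\sum_T\min\{|T|,\sigma_0^2\}\gtrsim c_Y^\tau\sigma_0^2 ,
$$
which is a contradiction. Thus $w\in\mathbb P_p$, and the normalization at $x_K$ gives $w=0$.

**Step 3.** By (6) and dominated convergence, $\|\nabla w_n\|_{L^q(K)}\to0$. Again by (6), $i_K(w_n)\to0$. This contradicts $i_K(w_n)=1$. ∎

*Proof of Theorem 9.* Hidden constants may now depend on $r$ and $\gamma$.

**Step 1 (polynomial data).** Let $\bar u$ and $\bar u_h$ be the exact and Galerkin solutions with $f$ replaced by $f_h$. The elementwise Poincaré inequality gives
$$
\|\nabla(u-\bar u)\|+\|\nabla(u_h-\bar u_h)\|\lesssim\operatorname{osc}_h. \tag{18}
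$$
Apply Section 3.2 with $\bar u_h$ in place of $v_h$, and let $\zeta_K$ be the resulting indicators. Then $\mathcal R|_{\mathcal X_h}=0$, so that $w=\bar u-\bar u_h$. Moreover, $\mathcal Lw\in\mathbb P_m$ on each $K\in\mathcal T_h$.

Lemmas 10 and 11 give
$$
\sum_K\zeta_K^\tau\lesssim\mu\sum_K[w]_K^\tau+C_\mu\sum_K\sum_{T\in\mathcal P}e_{T\cap K}(w)^\tau .
$$
By (11) and (12), $\sum_K[w]_K^\tau\lesssim\sum_K\zeta_K^\tau$. We fix $\mu$ so small that this term is absorbed.

**Step 2 (counting).** By shape regularity, a triangle of either partition overlaps only a bounded number of triangles of the other partition that are at least as large. Hence there are $\lesssim\#\mathcal P+\#\mathcal T_h$ pairs with $|T\cap K|>0$. Since $\bar u_h|_K\in\mathbb P_p$,
$$
\sum_{K,T}e_{T\cap K}(w)^2=\sum_{K,T}e_{T\cap K}(\bar u)^2\le\sum_Te_T(\bar u)^2\lesssim\sum_Te_T(u)^2+\operatorname{osc}_h^2 .
$$
Hölder's inequality with $1/\tau-1/2=p/2$ now bounds $(\sum_K\zeta_K^\tau)^{1/\tau}$ as claimed.

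**Step 3 (general $v_h$).** By (5),
$$
\eta_h(K,v_h)\lesssim\zeta_K+\operatorname{osc}(K)+\|v_h-\bar u_h\|_{H^1(\omega_K)} .
$$
By (18), the last two terms have $\ell^2$ norm $\lesssim\operatorname{osc}_h+\|\nabla(u_h-v_h)\|$. Their $\ell^\tau$ quasi-norm is larger by at most the factor $(\#\mathcal T_h)^{p/2}$. ∎

*Proof of Theorem 7.* The error bound is (13). Let $\mathcal P=\mathcal T_*$ attain $N(\varepsilon)$. By (5),
$$
\sum_{T\in\mathcal P}e_T(u)^2\le\|\nabla(u-u_*)\|^2\lesssim\varepsilon^2 .
$$
Moreover, $\operatorname{osc}_h+\|\nabla(u_h-v_h)\|\lesssim\varepsilon$, and $\#\mathcal T_h\lesssim N(\varepsilon)$ by (14). Theorem 9 gives $\eta_{h,\tau}(v_h)\lesssim N(\varepsilon)^{p/2}\varepsilon$. Inserting this into (14) proves $\#\mathcal T_\varepsilon\lesssim N(\varepsilon)$. ∎

**Remark 12 (predicting the number of elements).** The proof shows that
$$
N(C\varepsilon)\lesssim\#\mathcal T_h+\big(\eta_{h,\tau}(v_h)/\varepsilon\big)^{2/p}\lesssim N(\varepsilon)
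$$
for a fixed $C$. One solve thus determines the required number of elements up to constants. In [BLP26, Section 7.5], this number is extrapolated from a sequence of solves by regression.

If $f$ is piecewise of degree at most $m$ on $\mathcal T_0$, then $\mathcal T_h$ does not depend on $\varepsilon$. In that case, Theorem 9 also gives $\#\mathcal T_\varepsilon\lesssim\#\mathcal P$ for every partition $\mathcal P$ with angles at least $\gamma$ and $\sum_{T\in\mathcal P}e_T(u)^2\le\varepsilon^2$.

**Remark 13 (computational cost).** Assume the cost model of [BLP26], with a uniformly contractive solver of linear cost per step. Put $n:=\#\mathcal T_h$ and $\Lambda:=\log(2+\|\nabla u\|/\varepsilon)$. Steps (I)–(III) cost $O(n\Lambda+n\log n)$.

Step (IV) returns the coarsest refinement of $\mathcal T_h$ on which $\pi\le\vartheta$. Keeping the weights $W_K$ and using the tolerances $2^k\varepsilon$, $0\le k\lesssim\Lambda$, therefore gives nested meshes. They have $\lesssim n+2^{-2k/p}N(\varepsilon)$ elements and Galerkin error $\lesssim2^k\varepsilon$. Full multigrid along these meshes, with a fixed number of steps on each, carries out step (V).

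The total cost is $O(N(\varepsilon)+n\Lambda+n\log n)$. This is $O(N(\varepsilon))$ whenever $n(\Lambda+\log n)\lesssim N(\varepsilon)$, that is, whenever the data are sufficiently cheaper to resolve than the solution. For rough $f$, a logarithmic factor remains in the cost, though not in the size of the mesh.

## 7. Conclusion

For the planar problems considered here, a single round of a posteriori feedback determines an instance optimal mesh. The proof uses that singularities are isolated points and that graded meshes recover the full rate $p/2$. Edge singularities can destroy this property in three dimensions. We do not know whether $r=0$ is admissible. The constants have not been optimized, and we make no claim about practical runtimes.

## Appendix A. Proof of Lemma 1

Functions in $H^1_0(\Omega)$ are extended by zero.

**Step 1 (energy decay).** Consider discs $B_\sigma$ with a common center in $\overline\Omega$, and let $R\lesssim1$. Suppose that $w\in H^1_0(\Omega)$ satisfies
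$$
|(A\nabla w,\nabla v)|\le M(\sigma/R)^{1/2}\|\nabla v\|\quad\text{for all }\sigma\le R\text{ and }v\in H^1_0(\Omega\cap B_\sigma). \tag{19}
$$
We show by hole filling [Wid71] that there is $\alpha_0\in(0,1/2)$ with
$$
\|\nabla w\|_{B_\sigma}\lesssim(\sigma/R)^{\alpha_0}\big(\|\nabla w\|_{B_R}+M\big)\quad\text{for all }\sigma\le R. \tag{20}
$$
Let $4\sigma\le R$, with $\sigma$ below a fixed radius that depends only on $\Omega$, and put $U:=B_{4\sigma}\setminus B_\sigma$. Let $w_0$ be the mean of $w$ on $U$ if $B_{2\sigma}\subset\Omega$, and let $w_0:=0$ otherwise. In the latter case, the exterior cone condition shows that $w$ vanishes on a fixed fraction of $U$. In both cases, $\|w-w_0\|_U\lesssim\sigma\|\nabla w\|_U$.

Test with $\chi^2(w-w_0)$, where $\chi$ is a cutoff between $B_\sigma$ and $B_{2\sigma}$. For $E(\sigma):=\|\nabla w\|_{B_\sigma}^2$, this gives
$$
E(\sigma)\lesssim E(4\sigma)-E(\sigma)+M(\sigma/R)^{1/2}E(4\sigma)^{1/2}.
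$$
Rearranging and using Young's inequality, we obtain $E(\sigma)\le\theta E(4\sigma)+CM^2\sigma/R$ with a fixed $\theta<1$. Iteration proves (20).

**Step 2 (local pointwise bound).** Let $x\in\operatorname{int}K$ with $K\in\mathcal T\in\mathbb T$, let $R\le c_0h_K$, and center the discs at $x$. Suppose that $a(w,v)=G(v)$ for all $v\in H^1_0(\Omega\cap B_R)$, with $G$ and $M$ as in part (i). We claim that
$$
|\nabla^{p+1}w(x)|\lesssim R^{-\alpha}\min\{R,\rho_K(x)\}^{\alpha-p-1}\big(\|w\|_{H^1(B_R)}+M\big). \tag{21}
$$
For $v\in H^1_0(\Omega\cap B_\sigma)$, the Friedrichs and trace inequalities give
$$
|G(v)|+|(\boldsymbol b\cdot\nabla w+cw,v)|\lesssim\big(M\sigma/h_K+\sigma\|w\|_{H^1(B_R)}\big)\|\nabla v\| .
$$
Thus (19) holds with a multiple of $\|w\|_{H^1(B_R)}+M$ in place of $M$.

Now take $\sigma:=c_1\min\{R,\rho_K(x)\}$ with a small fixed $c_1$. Then $B_\sigma$ contains no vertex and meets at most one edge of $\mathcal T$. We apply the standard regularity estimate in the interior, at a straight interface, or at a straight Dirichlet boundary. It follows from tangential difference quotients; see [McL00, Chapter 4]. Away from the boundary, we first subtract the mean of $w$. After rescaling, the estimate reads
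$$
\sigma^{p+1}|\nabla^{p+1}w(x)|\lesssim\|\nabla w\|_{B_\sigma}+\sigma\|w\|_{B_\sigma}+M\sigma/h_K .
$$
Together with (20), this proves (21). The choice $R=c_0h_K$ proves part (i).

**Step 3 (far field).** In the setting of part (ii), put $B:=B_{R/2}(x)$. We claim that
$$
\|w\|_{H^1(B)}\lesssim M(H/R)^\alpha. \tag{22}
$$
For $R\le4H$, this follows from $\|\nabla w\|\lesssim M$. Otherwise, let $\varphi\in H^1_0(\Omega)$ solve $a(v,\varphi)=(w,v)_{H^1(B)}$ for all $v\in H_0^1(\Omega)$. Then $\|\nabla\varphi\|\lesssim\|w\|_{H^1(B)}$.

Pick $y\in S$. The disc $B_{R/2}(y)$ is disjoint from $B$. For $\sigma\le R/2$ and $v\in H^1_0(\Omega\cap B_\sigma(y))$, we therefore have
$$
|(A\nabla\varphi,\nabla v)|=|(\boldsymbol b\cdot\nabla v+cv,\varphi)|\lesssim\sigma^{1/2}\|\varphi\|_{L^4(\Omega)}\|\nabla v\|\lesssim\sigma^{1/2}\|\nabla\varphi\|\,\|\nabla v\| .
$$
Applying (20) to $\varphi$ gives
$$
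\|w\|_{H^1(B)}^2=G(\varphi)\le M\|\nabla\varphi\|_{B_H(y)}\lesssim M(H/R)^\alpha\|w\|_{H^1(B)},
$$
which is (22).

Finally, $a(w,v)=0$ for all $v\in H_0^1(\Omega\cap B)$. Apply (21) on the element $K\in\mathcal T_0$ that contains $x$, with zero load and radius $\min\{R/2,c_0h_K\}\simeq R$. Since $\rho_K(x)\ge\operatorname{dist}(x,V_0)$, (22) proves part (ii). ∎
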